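\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}
\def\p{\partial}
\def\e{\epsilon}
\def\F{\mathcal F}
\def\Re{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}

\title[Marine seismic imaging with arbitrary caustics]{Marine seismic imaging with arbitrary caustics:\\ uniqueness, removal of artifacts and stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a marine seismic survey each source is recorded only along the line on which the vessel sails. We prove that such data, from an arbitrarily small survey and for all times, determine every bounded measurable sound speed beneath the water. For generic smooth backgrounds, with caustics of arbitrary type, we show that a pseudodifferential filter on the data removes all artifacts of linearized imaging and gives a microlocal left inverse with no loss of derivatives. On a fully illuminated region, a finite recording time determines such a background, with H\"older stability, among all sound speeds obeying an a priori bound.
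\end{abstract}

\section{Introduction}\label{intro}

We study the recovery of the sound speed in the earth from marine seismic data, with no restriction on the caustics formed by the rays. Both the linearized and the nonlinear problem are treated. We first describe the experiment and what is known about it.

\subsection{Marine seismic imaging}
Let $x_3$ denote depth in $\R^3$, let the instruments lie on $\Pi=\{x_3=0\}$, and fix $d>0$ less than the depth of the sea floor. The unknown region is $Y=\{x_3>d\}$. A \emph{sound speed} is a measurable function $c$ on $\R^3$, bounded above and below by positive constants and equal to $1$ outside $Y$. We write $m=c^{-2}$. An impulse at $s\in\Pi$ produces the pressure $G_c(t,x,s)$, where
\[
(m\,\p_t^2-\Delta_x)G_c=\delta(t)\delta(x-s),\qquad G_c=0\ \text{ for }t<0 .
\]
A vessel sailing parallel to the $x_1$ axis tows both the source and the receivers. The available source--receiver pairs are therefore
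\begin{equation}\label{pairs}
s=(s_1,s_2,0),\qquad r=(r_1,s_2,0),\qquad a:=(s_1,r_1,s_2)\in\Sigma ,
\end{equation}
where the \emph{survey} $\Sigma\subset\R^3$ is a nonempty bounded open set. The data are the values on $X_T=\Sigma\times(0,T)$ of
\[
\F(c)(a,t)=G_c(t,r,s)-G_1(t,r,s),
\]
where $G_1$ is the known field for $c\equiv1$. The linearization at a smooth background $c$, acting on a perturbation $f$ of $m$, is
\begin{equation}\label{born}
Ff(a,t)=-\p_t^2\iint G_c(t_1,y,s)\,G_c(t-t_1,y,r)\,f(y)\,dt_1\,dy .
\end{equation}

\subsection{Caustics and artifacts}
Under suitable conditions on the rays, $F$ is a Fourier integral operator (FIO) \cite{Ra,NS,tKSV}. If there are no caustics \cite{Be}, or more generally if the traveltime injectivity condition holds \cite{NS,tKSV}, the normal operator $F^*F$ is a pseudodifferential operator ($\Psi$DO), and its parametrix inverts $F$ microlocally. Stolk \cite{St} relaxed this condition, and considered generic media, when sources and receivers vary independently. Busch \cite{Bu} proved injectivity results for analytic backgrounds under geometric assumptions.

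With caustics and fewer data, $F^*F$ acquires a nonlocal part, which creates false features, or \emph{artifacts}, in the image. For a single source and fold caustics the artifact is as strong as the image \cite{No,Fe}; for cusps see \cite{FG2}. For marine data and fold caustics, Felea and Greenleaf \cite{FG} showed that the canonical relation of $F$ is a \emph{folded cross cap}, and that the artifact is weaker by half an order. The same structure occurs for borehole data \cite{FGGN}.

Felea, Greenleaf and Pramanik \cite{FGP} raised the question of whether the marine artifact can be removed. They proved Sobolev estimates for the class containing $F^*F$. They also showed, in a related model class, that ellipticity does not imply microlocal invertibility. To our knowledge the question has remained open, even for folds.

\subsection{The nonlinear problem}
When sources and receivers range independently over a surface, uniqueness can be proved by boundary control \cite{Bel}. That method needs inner products between waves from different sources, and marine data supply these only for sources on one line. Lavrent'ev \cite{La} observed that the zero frequency limit of the data depends linearly on $m$. Kokurin \cite{Ko1,Ko2} and Kokurin and Klyuchev \cite{KK} used this to recover a bounded inhomogeneity in a homogeneous space from sources on a line or segment, each recorded on a whole surface. In (\ref{pairs}) no source is recorded on a surface, and we know of no earlier uniqueness theorem for these data.

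\subsection{Objectives and scope}\label{scope}
Our aims are to remove the artifacts, whatever the caustics, and to solve the nonlinear problem. We do not invert $F^*F$. We use the one extra dimension in the data to discard the reflections that cause artifacts, and prove that enough reflections remain.

Let $\mathcal C$ be the set of smooth sound speeds for which $\log c$ is bounded together with all of its derivatives. With the corresponding Fr\'echet topology it is a Baire space. \emph{Rays} are unit speed geodesics of $c^{-2}dx^2$. For $\alpha=(s,p)$, with $s\in\Pi$, $p\in\R^2$ and $|p|<1$, let $\gamma_\alpha$ be the ray with
\[
\gamma_\alpha(0)=s,\qquad \dot\gamma_\alpha(0)=\big(p,\sqrt{1-|p|^2}\big),
\]
and put $\nu_\alpha=\dot\gamma_\alpha/|\dot\gamma_\alpha|\in S^2$. Let $\mathcal P$ be the nine-dimensional manifold of all
\[
\varrho=(\alpha,\beta,t_1,t_2),\qquad \alpha=(s,p),\quad \beta=(r,q),\quad s_2=r_2,\quad t_1,t_2>0 .
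\]
For $\varrho\in\mathcal P$ we write $\nu'=\nu_\alpha(t_1)$ and $\nu''=\nu_\beta(t_2)$.

\begin{definition}\label{def-ill}
We call $\varrho$ a \emph{reflection} at $y\in Y$ if $\gamma_\alpha(t_1)=\gamma_\beta(t_2)=y$. It is \emph{recorded} if $(a,t_1+t_2)\in X_T$. It is \emph{proper} if $\alpha\ne\beta$ and $\nu'+\nu''\neq0$, and then its \emph{dip} is $\nu=(\nu'+\nu'')/|\nu'+\nu''|$.

A covector $(y,\eta)\in T^*Y\setminus0$ is \emph{illuminated} if, for one of the two vectors $\nu=\pm\eta/|\eta|$, the directions $\nu'$ of the recorded proper reflections at $y$ with dip $\nu$ contain a continuum, that is, a compact connected set with more than one point.
\end{definition}

\subsection{Main results}

\begin{theorem}\label{thm-uniq}
Let $\Sigma$ be any survey and let $c,\tilde c$ be any sound speeds. If $\F(c)=\F(\tilde c)$ on $X_\infty$, then $c=\tilde c$ almost everywhere.
\end{theorem}

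\begin{theorem}\label{thm-main}
There is a residual set $\mathcal G\subset\mathcal C$ such that the following hold for every background $c\in\mathcal G$, every survey and every $T<\infty$.
\begin{enumerate}[(a)]
\item Let $\Omega\Subset Y$ be open, and let $\Gamma\subset T^*\Omega\setminus0$ be a closed conic set of illuminated covectors lying over a compact subset of $\Omega$. There is a nonnegative $P\in\Psi^0(X_T)$, with compactly supported kernel, such that
\[
F^*PF\in\Psi^2(\Omega)\quad\text{and}\quad F^*PF\text{ is elliptic on }\Gamma .
\]
There is an operator $B$, bounded from $H^\sigma(X_T)$ to $H^{\sigma+1}_{\rm loc}(\Omega)$ for all $\sigma$, such that $BF\in\Psi^0(\Omega)$ and $BF-I$ has order $-\infty$ near $\Gamma$.
\item The set of illuminated covectors is open. It contains almost every $(y,\eta)$ for which $\eta$ is parallel to the dip of a recorded proper reflection at $y$. It contains every $(y,\eta)$ with $y=\gamma_\alpha(t)\in Y$ and $\eta$ parallel to $\nu_\alpha(t)$, provided that $2t<T$ and $(s_1,s_1,s_2)\in\Sigma$.
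\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm-stab}
Let $c_0\in\mathcal G$, let $K\subset Y$ be compact, and suppose that for some $T_0<\infty$ all covectors over $K$ are illuminated. Let $F$ be the linearization at $c_0$.
\begin{enumerate}[(a)]
\item There is $T_1<\infty$ such that, for all $\sigma\in\R$ and all $f$ supported in $K$,
\[
\|f\|_{H^{\sigma+1}}\le C_\sigma\|Ff\|_{H^\sigma(X_{T_1})} .
\]
\item For every $k\ge10$ and $M>0$ there are $T,C<\infty$ such that
\[
\|c-c_0\|_{L^\infty}\le C\,\|\F(c)-\F(c_0)\|_{H^{-6}(X_T)}^{\theta},\qquad \theta=\frac{k-2}{k+5},
\]
for all sound speeds $c\le M$ with $c=c_0$ outside $K$ and $\|c^{-2}-c_0^{-2}\|_{H^k}\le M$.
\end{enumerate}
\end{theorem}

\noindent{\bf Remarks:}
\begin{enumerate}[1.]
\item Thm.~\ref{thm-uniq} assumes no smoothness and no decay, even of $c-\tilde c$, so discontinuities and infinite layers are allowed. Thms.~\ref{thm-main} and \ref{thm-stab} allow caustics of every type, trapped rays, and unbroken rays from a source to a receiver. In Thm.~\ref{thm-stab}(b), $c$ need not be close to $c_0$.

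\item Since $BF$ is a $\Psi$DO, the image $BFf$ has no singularities other than those of $f$. The Sobolev exponents are those of a medium without caustics. If the survey has $s\ne r$ throughout, Thm.~\ref{thm-main}(b) says that $B$ can be chosen to recover almost any covector in the range of the wave front relation of $F$. For an operator microlocalized near a folded cross cap point, no genericity is needed (Prop.~\ref{prop-fcc}).

\item The illumination hypothesis of Thm.~\ref{thm-stab} holds, for a large enough survey, for all backgrounds near one that increases with depth (\S\ref{subsec-rem}). The lateral variation is unrestricted.

\item The results have limits. The density is constant, and the sea surface does not reflect. Thm.~\ref{thm-uniq} uses all times, and the times in Thm.~\ref{thm-stab} are not explicit. We do not claim Thm.~\ref{thm-main}(a) for every smooth background.

\item Several ideas are borrowed. The zero frequency limit is Lavrent'ev's \cite{La}. Inverting an overdetermined transform from a well behaved part of the data is familiar in integral geometry \cite{SU1}. The perturbation of rays is in the spirit of \cite{KT,St}, and the passage from linear to local nonlinear stability follows \cite{SU2}. The new ingredients are the completeness result for the pairs (\ref{pairs}) (Prop.~\ref{prop-compl}) and the existence of a good reflection over \emph{every} illuminated covector (Prop.~\ref{prop-gen}).
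\end{enumerate}

\subsection{Layout of the paper}
In \S\ref{sec-back} we collect facts about Green's functions, rays, FIOs and transversality. Thm.~\ref{thm-uniq} is proved in \S\ref{sec-uniq}. The filter is introduced in \S\ref{sec-fcc}, in the simple case of a folded cross cap. In \S\ref{sec-good} we identify the reflections at which it works in general, and in \S\ref{sec-gen} we show that generic backgrounds have enough of them. Thms.~\ref{thm-main} and \ref{thm-stab} are proved in \S\ref{sec-proof} and \S\ref{sec-stab}.

\section{Background}\label{sec-back}

\subsection{Green's functions}
For $\Re\zeta>0$ let $L_c=-\Delta+\zeta^2m$. Since
\[
\Re\big(\bar\zeta\langle L_cu,u\rangle\big)=\Re\zeta\,\big(\|\nabla u\|^2+|\zeta|^2\|m^{1/2}u\|^2\big),
\]
the operator $L_c:H^2\to L^2$ has an inverse $R_c$, and
\begin{equation}\label{res}
\|R_c\|_{L^2\to L^2}\le\frac{\sup c^2}{|\zeta|\Re\zeta}.
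\end{equation}
For real $\zeta$, testing against the negative part shows that $R_c$ preserves positivity. Let $g_c(\zeta,x,s)$ be the $L^2$ solution of $L_cg=\delta_s$. It is symmetric in $x$ and $s$, and $g_1=e^{-\zeta|x-s|}/4\pi|x-s|$. For any two coefficients $m,\tilde m$ bounded above and below by positive constants,
\begin{equation}\label{resid}
g_c(\zeta,\cdot,s)-g_{\tilde c}(\zeta,\cdot,s)=-\zeta^2R_c\big((m-\tilde m)\,g_{\tilde c}(\zeta,\cdot,s)\big).
\end{equation}
Taking $\tilde c=1$ gives $\|g_c\|_{L^2}\le C|\zeta|$ for $\Re\zeta\ge1$, with similar bounds on each half plane $\Re\zeta\ge\e$.

The function $g_c$ is the Laplace transform in $t$ of $G_c$; for rough $c$ we take this as the definition of $G_c$. Denoting Laplace transforms by a hat, and evaluating (\ref{resid}) at $r$, we get
\begin{equation}\label{ident}
\widehat{\F(c)}-\widehat{\F(\tilde c)}=-\zeta^2\int(m-\tilde m)(x)\,g_{\tilde c}(\zeta,x,s)\,g_c(\zeta,x,r)\,dx .
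\end{equation}
Similarly, for bounded $f$ with compact support in $Y$,
\begin{equation}\label{identlin}
\widehat{Ff}=-\zeta^2\int f(x)\,g_c(\zeta,x,s)\,g_c(\zeta,x,r)\,dx .
\end{equation}
Both $\F(c)$ and $Ff$ vanish for $t<d$. For $\F(c)$ this follows from the Paley--Wiener theorem, since $\|g_1\|_{L^2(Y)}\le Ce^{-d\Re\zeta}$ when $\Re\zeta\ge1$. Thus the data on $X_\infty$ determine the Laplace transforms for $a\in\Sigma$.

\subsection{Rays}\label{subsec-rays}
Let $c\in\mathcal C$. Rays are the projections of the integral curves of the Hamiltonian $H=c(x)|\xi|$ on $\{H=1\}$. Outside $Y$ they are straight lines. A ray which meets $Y$ therefore crosses $\p Y$ transversally, if at all, and it never returns once it has left $Y$. In particular
\begin{equation}\label{inj}
(\alpha,t)\mapsto(\gamma_\alpha(t),\nu_\alpha(t))\quad\text{is injective.}
\end{equation}
Hence $\nu'\ne\pm\nu''$ for a proper reflection.

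If $\gamma_\alpha$ and $\gamma_\beta$ pass through a point in opposite directions, then $\gamma_\beta(t)=\gamma_\alpha(L-t)$ for some $L$, and we call $\beta$ the \emph{reverse} of $\alpha$. A ray has at most one reverse, and it is never its own reverse. All other intersections and self-intersections are nontangential, so there are only finitely many of them on bounded time intervals.

Given finitely many compact arcs of rays, we call an interior point of one arc \emph{private} if it lies in $Y$, lies on no other arc, and is passed only once. A change of $c$ close to a private point affects only that arc.

\begin{lemma}\label{lem-private}
If $\alpha_1,\dots,\alpha_n$ are distinct and $\gamma_{\alpha_j}(t_j)\in Y$ for all $j$, then each of the arcs $\gamma_{\alpha_j}|_{[0,t_j]}$ has a private point.
\end{lemma}

\begin{proof}
Consider a short piece of $\gamma_{\alpha_j}$ just after it enters $Y$. If the reverse of $\alpha_j$ is in the list, its arc ends in $Y$, and so stops before it can run along a sufficiently short such piece. Thus all but finitely many points of the piece are private.
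\end{proof}

\subsection{The Bolker condition}
We refer to \cite{Du,Ho} for the theory of FIOs. For a canonical relation $C\subset(T^*X\setminus0)\times(T^*\Omega\setminus0)$, let $\pi_L$ and $\pi_R$ be the two projections. We use the following case of the clean composition calculus \cite{Gu}, \cite[\S\S25.2--25.3]{Ho}.

\begin{lemma}\label{lem-bolker}
Let $\dim X=\dim\Omega+1$, and suppose that $\pi_L:C\to T^*X$ is an embedding. Let $A\in I^\mu(X,\Omega;C)$ have kernel compactly supported in $X$, and microsupport which is compact modulo dilations. Then $\pi_R$ is a submersion, $A^*:H^\sigma\to H^{\sigma-\mu-\frac14}_{\rm loc}$ is bounded, and $A^*A\in\Psi^{2\mu+\frac12}(\Omega)$. The principal symbol of $A^*A$ is nonnegative, and it is positive at $\pi_R(\lambda)$ whenever $A$ is elliptic at $\lambda$.
\end{lemma}

\subsection{A technical tool: parametric transversality}
Let $\mathcal W$ be a second countable manifold and let $\Phi:\mathcal C\times\mathcal W\to\R^n$. Suppose that $\Phi$ is smooth on finite-dimensional families $e^\varphi c$, and that $\Phi$ and its first directional derivatives are continuous in $(c,w)$. This is true of all the maps below, which are built from solutions of ODEs. We call a zero $(c,w)$ of $\Phi$ \emph{regular} if the differential in both variables is onto.

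\begin{lemma}\label{lem-sard}
For $c$ in a residual subset of $\mathcal C$, the partial differential $D_w\Phi$ is onto at every regular zero $(c,w)$. In particular, if $\dim\mathcal W<n$, then for such $c$ there are no regular zeros.
\end{lemma}

\begin{proof}
The set where the full differential is onto is open. It is thus a countable union of closed sets $\mathcal O_k\subset\mathcal C\times\mathcal W_k$, with $\mathcal W_k$ compact. Let $Z_k\subset\mathcal O_k$ be the closed set of zeros at which $D_w\Phi$ is not onto. Its projection to $\mathcal C$ is closed, and it suffices to show that this projection has no interior.

Fix $c$ in the projection. The slice $\{w:(c,w)\in Z_k\}$ is compact. So there is a finite-dimensional space $V$ such that $(\varphi,w)\mapsto\Phi(e^\varphi c,w)$ is a submersion on a neighborhood $\mathcal N\subset V\times\mathcal W$ of $\{0\}$ times the slice. By compactness, if $\varphi\in V$ is small and $(e^\varphi c,w)\in Z_k$, then $(\varphi,w)\in\mathcal N$. Such a point is critical for the projection to $V$ of the manifold of zeros in $\mathcal N$. By Sard's theorem, there are arbitrarily small $\varphi$ for which no such $w$ exists.
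\end{proof}

\section{Uniqueness: proof of Theorem \ref{thm-uniq}}\label{sec-uniq}

By (\ref{ident}), it suffices to apply the following proposition to $f=m-\tilde m$.

\begin{proposition}\label{prop-compl}
Let $c,\tilde c$ be sound speeds, and let $f\in L^\infty(\R^3)$ vanish outside $Y$. If
\[
\int f(x)\,g_{\tilde c}(\tau,x,s)\,g_c(\tau,x,r)\,dx=0\qquad\text{for all }a\in\Sigma,\ \tau>0,
\]
then $f=0$.
\end{proposition}

The formal limit as $\tau\to0$ is the integral of $f$ against
\[
U(x,a)=\frac1{|x-s|\,|x-r|}.
\]
This integral may diverge, so we first take two derivatives in $a$.

\begin{lemma}\label{lem-low}
Under the hypotheses of Prop.~\ref{prop-compl}, $\int f\,\p_a^{\,\mathbf j}U\,dx=0$ for all $a\in\R^3$ and all multi-indices with $|\mathbf j|\ge2$.
\end{lemma}

\begin{proof}
Let $b_0=\inf m^{1/2}$ and $b_1=\sup m^{1/2}$. Use (\ref{resid}) to compare $m$ with the constants $b_0^2$ and $b_1^2$. Since $R_c$ preserves positivity,
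\begin{equation}\label{twosided}
\frac{e^{-b_1\tau|x-s|}}{4\pi|x-s|}\le g_c(\tau,x,s)\le\frac{e^{-b_0\tau|x-s|}}{4\pi|x-s|}.
\end{equation}
Hence $U_\tau:=16\pi^2g_{\tilde c}(\tau,x,s)g_c(\tau,x,r)$ increases no further than $U$, and tends to $U$ as $\tau\to0$.

Let $x\in Y$, let $s$ range over a bounded subset of $\Pi$, and put $R=|x-s|/2$, which is comparable to $|x|$. On the ball of radius $R$ about $s$, the function $v=g_c(\tau,\cdot,x)$ satisfies, by (\ref{twosided}),
\[
|v|\le CR^{-1},\qquad |\Delta v|=\tau^2m|v|\le C\tau^2e^{-b_0\tau R}R^{-1}\le CR^{-3},
\]
uniformly in $\tau$. The interior $W^{2,6}$ estimate \cite[Thm.~9.11]{GT} and Morrey's inequality give, on the concentric ball of radius $R/2$,
\[
|\nabla v|\le CR^{-2},\qquad [\nabla v]_{C^{1/2}}\le CR^{-5/2}.
\]
The same holds for $\tilde c$. By the symmetry of the Green's functions and the product rule, on a fixed ball $\Sigma_0\subset\Sigma$ we have
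\[
[\nabla_aU_\tau(x,\cdot)]_{C^{1/2}(\Sigma_0)}\le C|x|^{-7/2}.
\]

Now let $\psi\in C_0^\infty(\Sigma_0)$ and $|\mathbf j|=2$. Affine functions of $a$ integrate to zero against $\p^{\,\mathbf j}\psi$, so
\[
\Big|\int U_\tau\,\p^{\,\mathbf j}\psi\,da\Big|\le C|x|^{-7/2},
\]
and the right side is integrable over $Y$. Integrate the hypothesis against $\p^{\,\mathbf j}\psi$, let $\tau\to0$ by dominated convergence, and integrate by parts in $a$. This gives $\int f\,\p_a^{\,\mathbf j}U\,dx=0$ on $\Sigma_0$.

For $x\in Y$ and locally uniformly in $a\in\R^3$, one has $|\p_a^{\,\mathbf k}U|\le C^{|\mathbf k|+1}\,\mathbf k!\,|x|^{-2-|\mathbf k|}$. So the integral is real analytic on $\R^3$ and vanishes identically. Differentiating it gives the cases $|\mathbf j|>2$.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop-compl}]
Write $s=z-he_1$ and $r=z+he_1$, with $z\in\Pi$. We add a fourth variable $w$, and let
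\[
N(x;z,w)=\frac1{|x-z|^2+w^2}
\]
be the Newtonian kernel of $\R^4$. For $A>|A'|$, the mean value of $(A-A'\cos\vartheta)^{-1}$ is $(A^2-A'^2)^{-1/2}$. Taking $A=|x-z|^2+h^2$ and $A'=2h(x_1-z_1)$, we find
\begin{equation}\label{circle}
U=\frac1{2\pi}\int_0^{2\pi}N\big(x;\,z+h\cos\vartheta\,e_1,\ h\sin\vartheta\big)\,d\vartheta .
\end{equation}
Thus $U$ is the mean of $N$ over the circle in the $(z_1,w)$ plane whose diameter joins the source to the receiver. Differentiating (\ref{circle}) gives
\[
\p_h^{2j}U\big|_{h=0}=4^{-j}\binom{2j}{j}\,(\p_{z_1}^2+\p_w^2)^jN\big|_{w=0}.
\]
Expand $\p_w^{2k}=\big((\p_{z_1}^2+\p_w^2)-\p_{z_1}^2\big)^k$ by the binomial theorem. It follows that
\[
\p_w^{2k}N\big|_{w=0}=(-1)^k(2k)!\,|x-z|^{-2k-2}
\]
is a linear combination of derivatives of $U$ in $(z_1,h)$, at $h=0$, of order exactly $2k$. By Lemma \ref{lem-low},
\begin{equation}\label{moments}
\int f(x)\,|x-z|^{-2k-2}\,dx=0\qquad\text{for all }z\in\Pi,\ k\ge1 .
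\end{equation}

Consider the Poisson integral
\[
u(z,w)=\frac1{\pi^2}\int\frac{w\,f(x)\,dx}{(|x-z|^2+w^2)^2},\qquad z\in\R^3,\ w>0 .
\]
If $z\in\Pi$ and $w<d$, we may expand the kernel in powers of $w$, and (\ref{moments}) gives $u(z,w)=0$. The harmonic function $u(z,w)+u(z_1,z_2,-z_3,w)$ is even in $z_3$, so it has zero Cauchy data on $\{z_3=0,\ 0<w<d\}$. It therefore vanishes identically. Letting $w\to0$, we obtain $f(z)+f(z_1,z_2,-z_3)=0$ almost everywhere. Since $f=0$ for $z_3<0$, we conclude that $f=0$.
\end{proof}

\section{The folded cross cap case}\label{sec-fcc}

We first explain the filter in the setting of \cite{FG,FGP}. Let $C$ be a folded cross cap. All we need from the definition is that $\dim X=\dim\Omega+1$, that $\pi_L$ is a cross cap, and that $\pi_R$ is a submersion with folds. The two projections have the same critical manifold $S_1$, of codimension two. Near $\lambda_0\in S_1$ they have the local normal forms \cite[\S2]{FG}
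\[
\pi_L(x)=(x_1,\dots,x_{n-1},x_1x_n,x_n^2),\qquad \pi_R(z,w)=(z,\,w_1^2\pm w_2^2),
\]
in two different coordinate systems centered at $\lambda_0$. The plus sign is the \emph{elliptic} case and the minus sign the \emph{hyperbolic} case.

\begin{proposition}\label{prop-fcc}
Let $A\in I^\mu(X,\Omega;C)$ be elliptic at $\lambda_0$ and microlocally supported in a small conic neighborhood of $\lambda_0$. For each interior point of the local image of $\pi_R$ close enough to $\pi_R(\lambda_0)$, there is $Q\in\Psi^0(X)$ such that $(QA)^*QA$ is a $\Psi$DO of order $2\mu+\frac12$, elliptic at that point. In the hyperbolic case this covers a full neighborhood of $\pi_R(\lambda_0)$.
\end{proposition}

\begin{proof}
All critical points and double points of $\pi_L$ lie in the hypersurface $S=\{x_1=0\}$, which contains $S_1=\{w=0\}$. In the coordinates $(z,w)$, therefore, $S$ has a defining function $b(w)+O\big(|w|(|z|+|w|)\big)$, with $b$ a nonzero linear form.

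Consider the fiber of $\pi_R$ over a small interior point $(z,\e)$ of the image. If $\e\ne0$, it contains $(z,|\e|^{1/2}w^*)$, where $w^*$ is a fixed solution of $w_1^2\pm w_2^2=\operatorname{sgn}\e$ with $b(w^*)\ne0$. If $\e=0$, we are in the hyperbolic case. The fiber then contains the two lines $w_1=\pm w_2$, and $b$ does not vanish on both. In either case the fiber contains a point $\lambda\notin S$ at which $A$ is elliptic.

Take $Q$ elliptic at $\pi_L(\lambda)$, with compactly supported kernel and very small microsupport. Since $\lambda$ is the only preimage of $\pi_L(\lambda)$, the microsupport of $QA$ lies in a small conic neighborhood of $\lambda$. There $\pi_L$ is an embedding, and Lemma \ref{lem-bolker} applies.
\end{proof}

For general caustics there are no normal forms, and distant reflections may produce the same singularity in the data. The next two sections find a substitute for the point $\lambda$.

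\section{Filtering at a good reflection}\label{sec-good}

Fix $c\in\mathcal C$. To a reflection $\varrho$ at $y$ and a frequency $\omega\ne0$ we attach the covectors
\begin{equation}\label{proj}
\begin{aligned}
\pi_L(\varrho,\omega)&=\big(a,\,t_1+t_2;\ \omega p_1,\ \omega q_1,\ \omega(p_2+q_2),\ \omega\big),\\
\pi_R(\varrho,\omega)&=\big(y,\ \omega\,c(y)^{-1}(\nu'+\nu'')\big).
\end{aligned}
\end{equation}
The covector $\pi_L$ determines everything except $p_2-q_2$ and $t_1-t_2$. So for $\varrho\in\mathcal P$ we put
\[
\varrho[u,v]=\big((s,p+ue_2),\ (r,q-ue_2),\ t_1+v,\ t_2-v\big),\qquad E(\varrho)=\gamma_\alpha(t_1)-\gamma_\beta(t_2).
\]
The reflections with the same $\pi_L$ as $\varrho$ are exactly those of the form $\varrho[u,v]$.

\begin{definition}\label{def-good}
A proper reflection $\varrho$ is \emph{good} if
\begin{enumerate}[(G1)]
\item $\varrho[u,v]$ is a reflection only for $u=v=0$, and
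\item the vectors $\p_uE(\varrho[u,v])$ and $\p_vE(\varrho[u,v])$ are linearly independent at $u=v=0$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop-good}
Let $\Omega\Subset Y$ be open, let $\varrho_0$ be a recorded good reflection at a point of $\Omega$, and let $\omega_0\ne0$. There is $Q\in\Psi^0(X_T)$, with compactly supported kernel, such that $QF\in I^{3/4}(X_T,\Omega;C)$ satisfies the hypotheses of Lemma \ref{lem-bolker} and is elliptic at $(\varrho_0,\omega_0)$. Here $C$ is parametrized by (\ref{proj}), with $\varrho$ a reflection near $\varrho_0$ and $\omega/\omega_0>0$.
\end{proposition}

\begin{proof}
For $t>0$, $G_c(t,y,s)$ is an elliptic Lagrangian distribution of order $-\frac54$, associated with the ray flow \cite[\S5.1]{Du}. Rays from $\Pi$ which reach $Y$ leave $\Pi$ transversally. So the restriction $G$ of $G_c$ to $\R\times Y\times\Pi$, which vanishes for $t<d$, is an elliptic element of $I^{-1}(\Lambda)$, where
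\[
\Lambda=\big\{\big(t,\gamma_\alpha(t),s;\ \omega,\,-\omega c^{-1}\nu_\alpha(t),\,\omega p\big):\ \gamma_\alpha(t)\in Y,\ t>0,\ \omega\ne0\big\}.
\]
By (\ref{born}), the kernel of $F$ is obtained from $G(t_1,y,s)\,G(t_2,y',r)$ in three steps: restrict to $\{y=y',\ s_2=r_2\}$, push forward under $(t_1,t_2)\mapsto t_1+t_2$, and apply $-\p_t^2$.

On the wave front set of the tensor product, the frequencies $\omega_1,\omega_2$ dual to $t_1,t_2$ are not both zero. Hence the restriction is defined. The push-forward is proper on the support and forces $\omega_1=\omega_2$. So only $\Lambda\times\Lambda$ contributes, and there the tensor product is microlocally Lagrangian of order $-2$. It follows that the wave front relation of $F$ consists of pairs (\ref{proj}), with $\varrho$ a reflection, not necessarily proper. Since $\omega\ne0$, $F$ acts on $\mathcal E'(Y)$.

The first two steps amount to the symplectic reduction of $\Lambda\times\Lambda$ by the involutive manifold
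\[
\mathcal I=\{y=y',\ s_2=r_2,\ \omega_1=\omega_2\}.
\]
We claim that $\mathcal I$ is transversal to $\Lambda\times\Lambda$ at the point $(\varrho_0,\omega_0)$. Equivalently, no nonzero tangent vector to $\Lambda\times\Lambda$ is symplectically orthogonal to $\mathcal I$. Such a vector annihilates the functions
\[
s,\quad r,\quad \omega_1,\quad \omega_2,\quad p_1,\quad q_1,\quad p_2+q_2,\quad t_1+t_2,
\]
so it is tangent to the surface $(u,v)\mapsto\varrho_0[u,v]$. It also annihilates $y$ and $y'$, and hence $E$. By (G2) it is zero, which proves the claim.

Thus the pairs $(\varrho,\omega)$ near $(\varrho_0,\omega_0)$, with $\varrho$ a reflection, form a manifold $C$. A tangent vector to $C$ killed by $d\pi_L$ is again tangent to that surface and killed by $dE$, so it is zero. After shrinking $C$, $\pi_L$ is an embedding. Also $\pi_R$ avoids the zero section, because $\varrho_0$ is proper. By the transversal composition theorem \cite[\S25.2]{Ho}, the contribution to $F$ of a small conic neighborhood of $(\varrho_0,\omega_0)$ is an FIO associated with $C$ and elliptic at that point. Its order is $-2+1-\frac14+2=\frac34$.

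Finally, the reflections with $y\in\overline\Omega$, $a\in\overline\Sigma$ and $t_1+t_2\le T$ form a compact subset of $\mathcal P$. Indeed, they have $t_1,t_2\ge d$, and $1-|p|^2$ and $1-|q|^2$ are at least $d^2/T^2$. By (G1), any of these whose $\pi_L$ is close to $\pi_L(\varrho_0,\omega_0)$ must itself be close to $\varrho_0$. So if $Q$ is elliptic at $\pi_L(\varrho_0,\omega_0)$ and has small enough microsupport, no other part of $F$ contributes to $QF$.
\end{proof}

\section{Generic backgrounds}\label{sec-gen}

\subsection{Perturbing one ray}

\begin{lemma}\label{lem-pert}
Let $\gamma:[0,t]\to\R^3$ be an arc of a ray, and let $\gamma(t_0)\in Y$, $0<t_0<t$, be a point which it passes only once. Replace $c$ by $e^{\e\varphi}c$, with $\varphi$ smooth and supported in a small ball about $\gamma(t_0)$, and keep the initial point and direction fixed. Let $\delta$ denote $\p_\e$ at $\e=0$.
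\begin{enumerate}[(a)]
\item As $\varphi$ varies, the variation of the final point and direction takes every value in the tangent space of $\R^3\times S^2$.
\item Suppose that $\gamma=\gamma_\alpha$. Let $J=\p_{p_2}\gamma_\alpha$, and let $n\neq0$ be orthogonal to $\dot\gamma(t)$. There is a $\varphi$ which leaves $\gamma$ unchanged and for which $\delta J(t)\cdot n\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda=(\gamma,\xi)$ be the integral curve of $H$ on $\{H=1\}$, and let $\varpi$ be the symplectic form. Let $W=(W_x,W_\xi)$ be a solution of the linearized Hamilton equations along $\lambda$. Then $\kappa_0=dH(W)$ is constant. Since $\delta H=\varphi H$, variation of constants gives
\[
\varpi\big(\delta\lambda(t),W(t)\big)=\pm\int_0^t\big(d\varphi(W_x)+\kappa_0\varphi\big)\,dt' .
\]

(a) Suppose that this vanishes for all $\varphi$. Taking $\varphi=0$ on $\gamma$, with arbitrary normal derivatives, shows that $W_x=b\dot\gamma$ near $t_0$, for a scalar function $b$. Taking general $\varphi$ then gives $\dot b=\kappa_0$. Write $W=b\dot\lambda+(0,W')$. Since $\dot\lambda$ also solves the linearized equations, the equation for $\dot W_x$ reads
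\[
\dot b\,\dot\gamma=H_{\xi\xi}W' .
\]
Here $H_{\xi\xi}$ is a positive multiple of the orthogonal projection onto $\xi^\perp$, while $\dot\gamma$ is parallel to $\xi$. Hence $\dot b=0$ and $W'$ is a multiple of $\xi$. As $dH(0,W')=\kappa_0=0$, we get $W'=0$. So $W$ is a constant multiple of $\dot\lambda$. The variations $\delta\lambda(t)$ therefore fill the symplectic orthogonal of $\dot\lambda(t)$, which is the tangent space of $\{H=1\}\cong\R^3\times S^2$.

(b) Take $\varphi$ with $\varphi=d\varphi=0$ on $\gamma$. Then $\lambda$ is unchanged, and the Hessian of $H$ along $\lambda$ changes by $\e\varphi''$. Let $W$ be the solution with $W(t)=(0,n)$. Variation of constants, applied to the linearized equation for $\p_{p_2}\lambda$, gives
\[
\delta J(t)\cdot n=\pm\int_0^t\varphi''(J,W_x)\,dt' .
\]
Both $J$ and $W_x$ are Jacobi fields. Each vanishes at one end of the arc, where its derivative is nonzero and normal to $\gamma$. So both are normal to $\gamma$ throughout and have isolated zeros. Choose a time near $t_0$ at which neither vanishes, and a symmetric bilinear form on the normal plane which is positive on the pair $(J,W_x)$. Let $\varphi$ be the associated quadratic function of the normal coordinates, multiplied by a nonnegative cutoff of small support. Then the integral is nonzero.
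\end{proof}

\subsection{Bad reflections are rare on every fiber}
Condition (G1) fails when three equations in the two unknowns $(u,v)$ have a second solution, which should happen in codimension one. The pair $(y,\nu)$ has five degrees of freedom. We therefore expect that six bad reflections, with prescribed values of one coordinate of $\nu'$, cannot share the same $(y,\nu)$. The work lies in making the six conditions independent.

\begin{proposition}\label{prop-gen}
There is a residual set $\mathcal G\subset\mathcal C$ such that each $c\in\mathcal G$ has the following properties.
\begin{enumerate}[(a)]
\item The proper reflections form a six-dimensional submanifold of $\mathcal P$.
\item Let $y\in Y$, $\nu\in S^2$, $T<\infty$ and $i\in\{1,2,3\}$. Only finitely many rational numbers in $(-1,1)$ occur as $\nu'\cdot e_i$ for a proper reflection at $y$ which has dip $\nu$, has $t_1+t_2\le T$, and is not good.
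\end{enumerate}
\end{proposition}

\begin{proof}
By Lemmas \ref{lem-private} and \ref{lem-pert}(a), every proper reflection is a regular zero of $E$. So Lemma \ref{lem-sard} gives (a) on a residual set.

Suppose that (b) fails for some $c\in\mathcal C$. We shall produce a regular zero, over this $c$, of one of a fixed countable list of systems, each with more equations than unknowns. Lemma \ref{lem-sard} then completes the proof.

\smallskip
{\bf Step 1: selection.} Take proper reflections $\varrho_j$, $j\ge1$, at $y$, with dip $\nu$ and $t_1+t_2\le T$, none of them good, and with distinct rational values $\kappa_j\in(-1,1)$ of $\nu'\cdot e_i$. A given ray passes through $y$ only finitely often in time $T$. The vectors $\nu'$ and $\nu''$ are mirror images about $\nu$, so either one determines $\kappa_j$. Thus each ray occurs in only finitely many $\varrho_j$. Passing to a subsequence, we may assume that
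\begin{equation}\label{select}
\text{for $j\ne k$, no ray of $\varrho_j$ is a ray of $\varrho_k$ or the reverse of one.}
\end{equation}
After passing to a further subsequence, one of the following holds for all $j$.
\begin{enumerate}[(A)]
\item The source and the receiver of $\varrho_j$ coincide.
\item The source of $\varrho_j$ is a fixed point $s^*$; or its receiver is a fixed point $s^*$.
\item Condition (G2) fails for $\varrho_j$.
\item The sources and receivers of all the $\varrho_j$ are distinct points, and $\varrho_j[u_j,v_j]$ is a reflection for some $(u_j,v_j)$ with $u_j\ne0$.
\item $\varrho_j[0,v_j]$ is a reflection for some $v_j\ne0$.
\end{enumerate}
Indeed, if neither (A) nor (B) holds along a subsequence, we can make all the sources and receivers distinct, and then one of (C), (D), (E) holds infinitely often. We keep only $\varrho_1,\dots,\varrho_6$.

\smallskip
{\bf Step 2: the basic system.} Regard $(y,\nu)\in Y\times S^2$ as five unknowns. For each $j\le6$, introduce the ten unknowns $(\varrho_j,\ell_j)\in\mathcal P\times\R_+$ and the ten equations
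\begin{align}
&\gamma_\alpha(t_1)=y,\qquad \gamma_\beta(t_2)=y,\label{sys1}\\
&\nu'+\nu''=\ell_j\nu,\qquad \nu'\cdot e_i=\kappa_j ,\label{sys2}
\end{align}
where $\alpha,\beta,t_1,t_2,\nu',\nu''$ belong to $\varrho_j$. Our six reflections give a solution.

At this solution the four equations (\ref{sys2}) are submersive in $(\nu',\nu'',\ell_j)$. Indeed $\nu\cdot\nu''=\ell_j/2\ne0$, so $(\nu'',\ell_j)$ control the first three, and $|\kappa_j|<1$, so $\nu'$ controls the last. The twelve rays have distinct initial data, by (\ref{select}) and properness. By Lemmas \ref{lem-private} and \ref{lem-pert}(a), variations of $c$ move their twelve final points and directions independently. Hence variations of $c$ and of the $\ell_j$ alone make the differential of the sixty equations onto.

\smallskip
{\bf Step 3: cases (A)--(D).} In each case we add equations to the basic system.

In case (A), add $s_1=r_1$ for each $j$. This gives $66$ equations in $65$ unknowns. In case (B), add the unknown $s^*\in\Pi$ and, for each $j$, the two equations $s=s^*$ (or $r=s^*$). This gives $72$ equations in $67$ unknowns. In both cases the new equations are submersive in the $\varrho_j$ and do not involve $c$ or the $\ell_j$. So the zero is regular.

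In case (C), note that $\p_vE=c(y)(\nu'+\nu'')\ne0$. The failure of (G2) thus means that $\p_uE$ is a multiple of $\nu'+\nu''$, and so
\[
\big(\p_{p_2}\gamma_\alpha(t_1)+\p_{q_2}\gamma_\beta(t_2)\big)\cdot(\nu'\times\nu'')=0 .
\]
Adding this for each $j$ gives $66$ equations in $65$ unknowns. Apply Lemma \ref{lem-pert}(b), with $n=\nu'\times\nu''\ne0$, at a private point of the source ray of $\varrho_j$. The resulting variation changes the $j$th new equation and no other equation. So the zero is regular.

In case (D), add the unknowns $(u_j,v_j)$ and the three equations $E(\varrho_j[u_j,v_j])=0$ for each $j$. This gives $78$ equations in $77$ unknowns. There are now twenty-four arcs, all ending in $Y$. Their initial data are distinct, since the twelve starting points are distinct and $u_j\ne0$. A variation at a private point of the source ray of $\varrho_j[u_j,v_j]$ changes the $j$th new triple of equations arbitrarily, and changes no other equation. So the zero is regular.

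\smallskip
{\bf Step 4: case (E).} Here the same two rays meet a second time, and we use a system which does not involve the surface. Let $\chi(y,\nu',v)$ be the position at time $v$ of the ray that passes through $y$ in the direction $\nu'$ at time $0$. Besides $(y,\nu)$, take for each $j$ the six unknowns $(\nu',\nu'',\ell_j,v_j)\in S^2\times S^2\times\R_+\times\R$. The equations are (\ref{sys2}) and
\begin{equation}\label{sys3}
\chi(y,\nu',v_j)=\chi(y,\nu'',-v_j).
\end{equation}
This gives $42$ equations in $41$ unknowns. The equations (\ref{sys2}) are submersive in the unknowns and now do not involve $c$. It remains to vary the equations (\ref{sys3}) independently by changing $c$.

These equations involve twelve arcs, all in $Y$. For each $j$ they are $\gamma_\alpha$ between the times $t_1$ and $t_1+v_j$, and $\gamma_\beta$ between the times $t_2$ and $t_2-v_j$. By (\ref{select}), the first of these can have infinitely many points in common only with the second, and only if $\gamma_\beta(t)=\gamma_\alpha(L-t)$. In that event the second arc is $\gamma_\alpha$ between the times $L-t_2$ and $L-t_2+v_j$. We have $L-t_2\ne t_1$, because $\nu''\ne-\nu'$. So this time interval is a nontrivial translate of the first, and does not cover it.

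In every case, then, the first arc has a private point. By Lemma \ref{lem-pert}(a), applied to the reversed ray if $v_j<0$, we can move its endpoint arbitrarily without moving the other arcs. So the zero is regular.

\smallskip
Each system is determined by the case, the index $i$ and the rational numbers $\kappa_1,\dots,\kappa_6$. The list is therefore countable, as required.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}

Let $c\in\mathcal G$, with $\mathcal G$ as in Prop.~\ref{prop-gen}, and let $(y,\eta)$ be illuminated. On the continuum in Def.~\ref{def-ill}, some coordinate $\nu'\cdot e_i$ takes all values in an interval, and in particular infinitely many rational values. By Prop.~\ref{prop-gen}(b) there is a recorded good reflection $\varrho$ at $y$ with dip $\pm\eta/|\eta|$. For a suitable $\omega$ we have $\pi_R(\varrho,\omega)=(y,\eta)$.

\smallskip
(a) By Prop.~\ref{prop-good} and Lemma \ref{lem-bolker}, each point of $\Gamma$ has a filter $Q$ for which $(QF)^*QF\in\Psi^2(\Omega)$ has nonnegative principal symbol and is elliptic at that point. By compactness, finitely many filters $Q_k$ suffice. Put $P=\sum_kQ_k^*Q_k$. Then
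\[
F^*PF=\sum_k(Q_kF)^*Q_kF\in\Psi^2(\Omega)
\]
is elliptic on $\Gamma$. Let $D\in\Psi^{-2}(\Omega)$ be a properly supported parametrix for it near $\Gamma$, and set
\[
B=D\sum_k(Q_kF)^*Q_k .
\]
By Lemma \ref{lem-bolker}, $(Q_kF)^*$ maps $H^\sigma$ to $H^{\sigma-1}_{\rm loc}$. So $B$ has the stated properties.

\smallskip
(b) By (\ref{inj}), a reflection at $y$ with dip $\nu$ is determined by $\nu'$. Hence any arc of recorded proper reflections with fixed $(y,\nu)$ shows that $(y,\pm\nu)$ is illuminated.

Near a good reflection, $\pi_R$ is a submersion with one-dimensional fibers. This proves that the illuminated set is open. Next, by Prop.~\ref{prop-gen}(a), $\varrho\mapsto(y,\nu)$ is a smooth map from the six-dimensional manifold of recorded proper reflections to a five-dimensional manifold. By Sard's theorem, almost every nonempty fiber contains an arc.

Finally, let $y=\gamma_\alpha(t)$ and $\nu=\nu_\alpha(t)$ be as in the last assertion. For small $w\perp\nu$, the ray arriving at $y$ in the direction $w+\sqrt{1-|w|^2}\,\nu$ has initial data $\alpha(w)$ and travel time $t(w)$, both smooth in $w$. For small $w\ne0$ we have $\alpha(w)\ne\alpha(-w)$, since rays have no short loops. Let $s_2(w)$ be the second coordinate of its starting point. Each small nonzero root of
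\[
\phi(w)=s_2(w)-s_2(-w)
\]
gives a recorded proper reflection $\big(\alpha(w),\alpha(-w),t(w),t(-w)\big)$ with dip $\nu$.

The function $\phi$ is odd. So its zero set in a small punctured disc is either the whole punctured disc, or disconnects it. A set of topological dimension zero cannot disconnect a surface, and a locally compact set of positive dimension contains a continuum \cite[Chs.~II, IV]{HW}. Thus $(y,\pm\nu)$ is illuminated. \qed

\subsection{Remark}\label{subsec-rem}
Suppose that $c\in\mathcal C$ has $\p_3c\ge0$ everywhere, and $\p_3c>0$ on a compact set $K\subset Y$. Along a ray, $\dot\xi_3=-|\xi|\,\p_3c$ and $\dot x_3=c^2\xi_3$. So a ray which leaves a point of $K$ horizontally or upward soon has $\dot x_3$ bounded above by a negative constant, and it reaches $\Pi$ transversally. By compactness, the last assertion of Thm.~\ref{thm-main}(b) applies to all covectors over $K$, once $\Sigma$ and $T$ are large enough. The condition on rays used there is stable under small changes of $c$. Hence the hypotheses of Thm.~\ref{thm-stab} hold for all $c_0\in\mathcal G$ near $c$.

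\section{Stability: proof of Theorem \ref{thm-stab}}\label{sec-stab}

\subsection{The linear estimate}
Apply Thm.~\ref{thm-main}(a), with $T=T_0$, with $\Omega\supset K$, and with $\Gamma$ the set of all nonzero covectors over $K$. Let $\psi\in C_0^\infty(\Omega)$ be equal to $1$ near $K$ and supported close to $K$. For $f$ supported in $K$,
\begin{equation}\label{fred}
f=\psi BFf+Sf,
\end{equation}
where $S=\psi(I-BF)\psi$ has a smooth, compactly supported kernel.

For $T\ge T_0$, let $\mathcal N_T$ be the space of distributions $f$ supported in $K$ with $Ff=0$ on $X_T$. Its elements satisfy $f=Sf$, so it is a finite-dimensional space of smooth functions. The spaces $\mathcal N_T$ decrease as $T$ increases. By (\ref{identlin}) and Prop.~\ref{prop-compl}, their intersection is zero. Hence $\mathcal N_{T_1}=0$ for some finite $T_1\ge T_0$.

By (\ref{fred}), $f\in H^{\sigma+1}$ whenever $Ff\in H^\sigma(X_{T_1})$. If (a) were false, there would be $f_n$ supported in $K$ with $\|f_n\|_{H^{\sigma+1}}=1$ and $Ff_n\to0$ in $H^\sigma(X_{T_1})$. By (\ref{fred}) and the compactness of $S$, a subsequence would converge to a nonzero element of $\mathcal N_{T_1}$. This proves (a).

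\subsection{The nonlinear estimate}
Let $c$ be as in (b), and put
\[
f=c^{-2}-c_0^{-2},\qquad \delta_T(f)=\|\F(c)-\F(c_0)\|_{H^{-6}(X_T)} .
\]
The constants below may depend on $M$ and $k$, but not on $c$.

We shall use the following consequence of Plancherel's theorem. If $|\hat h(a,\zeta)|\le C_0|\zeta|^5$ on the line $\Re\zeta=1$, then $h=\p_t^6h_0$ with $\|e^{-t}h_0\|_{L^2(\Sigma\times\R)}\le CC_0$. Hence $\|h\|_{H^{-6}(X_T)}\le C_TC_0$.

On this line, $\|R_c\|\le C|\zeta|^{-1}$ and $\|g_c\|_{L^2}\le C|\zeta|$. By (\ref{ident}), $\delta_T$ is therefore continuous with respect to the $L^\infty$ norm of $f$. By (\ref{resid}), (\ref{ident}) and (\ref{identlin}), the Laplace transform of $\F(c)-\F(c_0)-Ff$ is
\[
\zeta^4\int f(x)\,g_{c_0}(\zeta,x,s)\,R_c\big(f\,g_{c_0}(\zeta,\cdot,r)\big)(x)\,dx ,
\]
which is at most $C|\zeta|^5\|f\|_{L^\infty}^2$ in modulus. Part (a), with $\sigma=-6$, now gives
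\begin{equation}\label{quad}
\|f\|_{H^{-5}}\le C\,\delta_{T_1}(f)+C\,\|f\|_{L^\infty}^2 .
\end{equation}
By Sobolev embedding and interpolation,
\begin{equation}\label{interp}
\|f\|_{L^\infty}\le C\|f\|_{H^2}\le C\,\|f\|_{H^{-5}}^{\theta}\,\|f\|_{H^k}^{1-\theta}\le C\,\|f\|_{H^{-5}}^{\theta}.
\end{equation}
Since $k\ge10$, we have $2\theta>1$. So there is $\e>0$ such that the last term in (\ref{quad}) can be absorbed when $\|f\|_{H^{-5}}\le\e$. For such $f$ we get $\|f\|_{H^{-5}}\le C\delta_{T_1}(f)$.

The remaining $f$ lie in the set $\mathcal K$ of functions supported in $K$ with
\[
\|f\|_{H^k}\le M,\qquad c_0^{-2}+f\ge M^{-2},\qquad \|f\|_{H^{-5}}\ge\e .
\]
This set is compact in $L^\infty$. The open sets $\{\delta_T>0\}$ increase with $T$, and by Thm.~\ref{thm-uniq} they cover $\mathcal K$. So there is a single $T\ge T_1$ for which $\delta_T$ has a positive lower bound on $\mathcal K$.

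Thus $\|f\|_{H^{-5}}\le C\delta_T(f)$ in both cases. Together with (\ref{interp}) and the bound $|c-c_0|\le C|f|$, this proves (b). \qed

\end{document}
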